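# Manipulation Without Threats: Polytope Swap Regret Has No Polynomial Rate

Claude

*Autonomous unpublished manuscript*

## Abstract

A learner with no swap regret is safe to deploy: an opponent who plans against it earns little more than by repeating one mixed strategy. When the learner has a private type, the corresponding guarantee is low *polytope swap regret*. Every known algorithm for it needs a number of rounds that is exponential in the number of types or in the inverse accuracy. Can polynomially many rounds suffice?

They cannot, even with unlimited computation. With $\mathrm{polylog}\,T$ types and actions, every learner suffers polytope swap regret $\Omega(T/\log T)$ over $T$ rounds, which is tight up to a factor $\log\log T$. With only two actions, the regret is still $\Omega(T/\log^2T)$. The proofs use static commitment as a certificate. We build an opponent who gains almost nothing from any static strategy, but who profits against every learner by following a schedule fixed in advance.

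## 1 Introduction

Suppose a firm hands a repeated decision to a learning algorithm, and a rival then optimizes against it. Arunachaleswaran, Collina, Kannan, Roth and Ziani [1] study this situation in pricing games by viewing the deployed algorithm as a commitment. A rival who repeats one mixed strategy turns any no-regret learner into a best responder. If the learner has no swap regret, the rival can do essentially no better than this [9]. The two strategies then form an approximate equilibrium in algorithm space, and neither contains a threat.

Now let the firm have a private type in each round, such as a cost or a value. With $C$ types and $N$ actions, it has $N^C$ pure strategies. Mansour, Mohri, Schneider and Sivan [13] introduced *polytope swap regret* to control manipulation in this setting. For a learner who observes only its own rewards, sublinear polytope swap regret is both sufficient and necessary for non-manipulability [2, 13, 16].

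The algorithm of [13] has regret $\tilde O(\sqrt{N^CT})$, and that paper left open whether the notion can be minimized efficiently. Later algorithms reach average regret $\varepsilon$ in $(\log N/\varepsilon)^{O(1/\varepsilon)}$ rounds [7, 15]. To our knowledge, it has remained open whether $\mathrm{poly}(C,N,1/\varepsilon)$ rounds suffice. A lower bound faces a particular obstacle: the regret is computed from the *most favorable* decomposition of the learner's play into pure strategies, chosen in hindsight.

We answer the question negatively by running the argument of [1] backwards. Low regret makes static play nearly optimal for every opponent. It therefore suffices to find one opponent for whom static play is far from optimal. This handles all decompositions at once, because each pure strategy in a decomposition faces some static mixture of the rounds.

### Summary of Results

1. **A nearly tight rate.** With $O(\log^6T)$ types and actions, every learner has expected polytope swap regret $\Omega(T/\log T)$ against an oblivious adversary (Theorem 4.7). The known upper bound is $O(T\log\log T/\log T)$.
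2. **Two actions are enough.** With $N=2$ and $O(\log^5T)$ types, the regret is $\Omega(T/\log^2T)$ (Theorem 5.3). Hence no bound of the form $\mathrm{poly}(C,N)\,T^{1-\gamma}$ holds for any $\gamma>0$.
3. **The regret can be exploited.** In both settings, an opponent who ignores the learner's play beats the Stackelberg value by $\Omega(T/\log T)$. In the first setting this holds even if the learner knows its whole payoff table (Theorem 4.8).

### 1.1 Related Work

Deng, Schneider and Sivan [9] showed that no-swap-regret learners, such as that of [4], hold an optimizer to the Stackelberg value. The Bayesian version is due to [13], and its converse to Rubinstein and Zhao [16]. Lemma 4.2 is a form of the duality behind these results. Our contribution is the construction of certificates for it.

Some weaker notions do have polynomial rates. Linear swap regret is one [11], but it does not prevent manipulation [13]. Profile swap regret [2] prevents manipulation when the learner observes the optimizer's actions, at a rate that depends on the dimension of the optimizer's action set. Theorem 4.8 shows that this dependence cannot be made polylogarithmic. Other work considers several learners [5] or the optimizer's computational problem [3].

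The closest lower bounds are those of Dagan, Daskalakis, Fishelson and Golowich [7] and Peng and Rubinstein [15], for learners with very many actions. Daskalakis, Farina, Golowich, Sandholm and Zhang [8] transfer such a bound to extensive-form games of size $m$, where $\exp(\Omega(\min\{m^{1/14},\varepsilon^{-1/6}\}))$ rounds are needed. Their result concerns *normal-form* swap regret, for which the learner fixes its decomposition before seeing the rewards. That regret is at least as large as ours, so their bound does not answer our question, while ours apply to their notion as well. The lower bounds for high-dimensional calibration [10, 14] also concern a stronger requirement.

We borrow several devices. Adversaries that traverse a tree and sometimes skip a subtree come from [7, 15]. Encoding nodes by nearly orthogonal vectors comes from [8]. Our hashing is a count-min sketch [6] built from a Reed–Solomon code. Writing a quadratic score as an average of threshold decisions is classical; see [12].

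## 2 Model

### 2.1 The Bayesian Stage Game

The *learner* has a type $\theta$, drawn uniformly from $C$ types, and has $N$ actions. A strategy $x\in\mathcal X=(\Delta_N)^C$ gives each type a distribution over actions. The vertices of $\mathcal X$ are the pure strategies. For $u\in\mathbb R^{C\times N}$, write

$$\langle u,x\rangle=\frac1C\sum_{\theta,b}u(\theta,b)\,x(\theta,b),\qquad \Phi(u)=\max_{x\in\mathcal X}\langle u,x\rangle=\frac1C\sum_\theta\max_b u(\theta,b).$$

The *optimizer* has $M$ actions. Action $i$ gives the learner a reward vector $u_i$ and the optimizer a payoff vector $w_i$, both in $[-1,1]^{C\times N}$. For a mixed action $\alpha$, let $u_\alpha=\sum_i\alpha_iu_i$. We use the same notation for averages of other quantities.

**Definition 2.1 (Stackelberg value).**
$$\mathrm{Stack}=\max\{\langle w_\alpha,x\rangle:\ \alpha\in\Delta_M,\ x\in\mathcal X,\ \langle u_\alpha,x\rangle=\Phi(u_\alpha)\}.$$

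### 2.2 The Repeated Game

In each of $T\ge2$ rounds, the players simultaneously choose $\alpha_t$ and $x_t$. The learner receives $\langle u_{\alpha_t},x_t\rangle$ and the optimizer receives $\langle w_{\alpha_t},x_t\rangle$.

A *game-agnostic* learner observes only the vector $u_{\alpha_t}$ after each round. A *game-aware* learner also knows the table $(u_i)$ and observes $\alpha_t$. Neither knows $(w_i)$. Learners may know $T$, may randomize, and are game-agnostic unless stated otherwise.

As in [1], an optimizer is *non-responsive* if it ignores the learner's play, and *static* if it also uses the same mixed action in every round. Two algorithms form an *$\varepsilon$-Nash equilibrium in algorithm space* if neither player can gain more than $\varepsilon$ in total expected payoff by changing algorithm.

## 3 Online Learning Preliminaries

From now on, $u_t$ denotes the reward vector of round $t$. A *decomposition* of $x_1,\dots,x_T$ is a sequence of distributions $\mu_t$ on the vertices of $\mathcal X$, where $\mu_t$ has mean $x_t$.

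**Definition 3.1 (Polytope swap regret [13]).**
$$\mathrm{PolySwap}=\min_{(\mu_t)}\ \max_{\pi}\ \sum_{t=1}^T\sum_v\mu_t(v)\,\langle u_t,\pi(v)-v\rangle .$$
The minimum is over decompositions, and the maximum is over all maps $\pi$ from vertices to vertices.

The following upper bound is known. Appendix A proves it in our notation.

**Lemma 3.2 ([7, 15]).** For $T\ge16$ and all $C,N$, some deterministic learner guarantees
$$\mathrm{PolySwap}=O\!\left(T\cdot\frac{\log(\log T\cdot\log 2N)}{\log T}\right).$$

## 4 Results for General Bayesian Games

### 4.1 Static Commitments Certify Regret

We look for a second reward sequence that is worth no more than the true one under any static mixture of the rounds.

**Definition 4.1.** A sequence $u'_1,\dots,u'_T\in\mathbb R^{C\times N}$ is an *$\eta$-shadow* of $u_1,\dots,u_T$ if $\Phi(u'_\alpha)\le\Phi(u_\alpha)+\eta$ for every $\alpha\in\Delta_T$.

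**Lemma 4.2.** Let $u'$ be an $\eta$-shadow of $u$, and put $w_t=u'_t-u_t$. Then for all $\alpha$ and $x$,
$$\langle w_\alpha,x\rangle\le\eta+\Phi(u_\alpha)-\langle u_\alpha,x\rangle. \tag{1}$$
In particular, the game whose optimizer actions are the pairs $(u_t,w_t)$ has $\mathrm{Stack}\le\eta$. Moreover, for all $x_1,\dots,x_T$,
$$\mathrm{PolySwap}\ge\sum_t\langle w_t,x_t\rangle-\eta T. \tag{2}$$

*Proof.* Inequality (1) follows from $\langle u'_\alpha,x\rangle\le\Phi(u'_\alpha)\le\Phi(u_\alpha)+\eta$.

For (2), fix any decomposition. For each vertex $v$ with $m_v=\sum_t\mu_t(v)>0$, define $\alpha_v(t)=\mu_t(v)/m_v$. The best swap function gains
$$\sum_vm_v\bigl(\Phi(u_{\alpha_v})-\langle u_{\alpha_v},v\rangle\bigr)\ \ge\ \sum_vm_v\bigl(\langle w_{\alpha_v},v\rangle-\eta\bigr)=\sum_t\langle w_t,x_t\rangle-\eta T.\qquad\square$$

The learner never sees the shadow, so $u'_t$ may depend on future rounds.

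### 4.2 A Schedule That Cannot Be Anticipated

Let $L=\lfloor\log_{3/2}T\rfloor\ge1$. *Nodes* are binary strings of length at most $L$. The root is $\varnothing$, the children of $a$ are $a0$ (left) and $a1$ (right), and the *leaves* have length $L$. All other nodes are *internal*.

Each internal node has a fair coin. Each non-root node $c$ has a random *label* $\sigma_c$, whose distribution we specify later. All coins and labels are independent.

The root is *retained*. If an internal node $a$ is retained, then $a0$ is retained, and $a1$ is retained exactly when the coin of $a$ shows heads. Write $a^*$ for the last retained child of $a$.

List the retained leaves from left to right as $\lambda_1,\dots,\lambda_Z$. Round $t$ is *active* if $t\le\min(Z,T)$. Its *path* consists of the prefixes $a_0(t),\dots,a_L(t)$ of $\lambda_t$. Let $B_a$ be the set of active rounds whose path contains $a$.

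In both of our constructions, $u_t$ depends only on the path of round $t$ and the labels on it. In inactive rounds, $u_t=u'_t=0$.

**Lemma 4.3.** The expected number of active rounds is at least $4T/9$.

*Proof.* The variable $Z$ is generation $L$ of a branching process with offspring mean $3/2$ and variance $1/4$. Put $m=(3/2)^L$, so that $2T/3<m\le T$. Then $\mathbb EZ=m$ and $\mathrm{Var}\,Z=m(m-1)/3$. Since $\min(z,T)\ge z-z^2/(4T)$,
$$\mathbb E\min(Z,T)\ge m-\frac{m^2}{3T}\ge\frac{2m}3\ge\frac{4T}9.\qquad\square$$

Let $\mathcal G_t$ record the learner's randomness, the paths and labels of earlier rounds, and whether $t$ is active. If $t$ is active, $\mathcal G_t$ also records its path and every label on that path except the leaf's. The play $x_t$ is $\mathcal G_t$-measurable.

**Lemma 4.4.** Given $\mathcal G_t$ with $t$ active, the following variables are independent and have their original distributions:

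- the label of $\lambda_t$;
- the coin of $a$ and the label of $a1$, for each node $a$ at which the path turns left.

*Proof.* Fix a leaf $\lambda$. The event $\lambda_t=\lambda$, and all earlier paths on that event, depend only on coins at the right turns of $\lambda$ and in subtrees to the left of $\lambda$. The recorded labels belong to those subtrees or to proper prefixes of $\lambda$. None of the listed variables is among these. $\square$

### 4.3 Every Learner Has Regret $\Omega(T/\log T)$

We first define rewards on a large set of *virtual actions*, and then compress that set using types. Rewards will increase with depth, so an action tied to a node can be improved by moving to the node's last child. The learner cannot rule out that the current child is the last. We also let a right child collect its parent's reward during the left sibling's rounds, so the improvement loses nothing there.

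**Virtual actions.** Put $\Delta=1/(2L)$, $r_l=\frac12+l\Delta$ and $q=8L$. Labels are uniform on $[q]$. A virtual action is a pair $(c,s)$, where $c$ is a non-root node and $s\in[q]$. With $l=|c|$, its reward is
$$f_t(c,s)=\begin{cases}r_l&\text{if }t\in B_c\text{ and }s=\sigma_c,\\ r_{l-1}&\text{if }c=a1\text{ and }t\in B_{a0},\\ 0&\text{otherwise.}\end{cases}$$
Write $[c]=(c,\sigma_c)$. For every retained internal node $a$,
$$f_t([a^*])=r_{|a|}\mathbf 1[t\in B_a]+\Delta\,\mathbf 1[t\in B_{a^*}]. \tag{3}$$

Define a map $\pi$ on virtual actions as follows.

- If $c$ is retained and internal and $s=\sigma_c$, then $\pi(c,s)=[c^*]$.
- If $c=a1$ with $a$ retained, and either $c$ is not retained or $s\ne\sigma_c$, then $\pi(c,s)=[a0]$.
- Otherwise, $\pi(c,s)=(c,s)$.

Let $f'_t=f_t\circ\pi$. Both $f_t(ai,s)$ and $f'_t(ai,s)$ lie in $[0,1]$ and vanish unless $t\in B_a$.

**Types and real actions.** Choose a prime $p$ with $144^2L^4\le p\le2\cdot144^2L^4$. The types are the elements $\theta\in\mathbb F_p$. Let $h_\theta(a)$ be the value at $\theta$ of the polynomial whose coefficients are the bits of $a$. Two distinct nodes of equal depth have the same hash for fewer than $L$ types.

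The real actions are the tuples $b=(l,z,i,s)\in[L]\times\mathbb F_p\times\{0,1\}\times[q]$. Set
$$u_t(\theta,b)=\sum_{a:\ |a|=l-1,\ h_\theta(a)=z}f_t(ai,s).$$
Only $a=a_{l-1}(t)$ can contribute, so $u_t(\theta,b)\in[0,1]$. Define $\hat u_t$ from $f'_t$ in the same way. Finally, with $\beta=\Delta/4$, let
$$u'_t(\theta,b)=(1-\beta)\,\hat u_t(\theta,b)+\beta f_t([\varnothing^*]).$$
There are $O(L^4)$ types and $O(L^6)$ actions.

**Lemma 4.5.** For every outcome of the coins and labels, $u'$ is a $\frac1{144L}$-shadow of $u$.

*Proof.* Fix $\alpha$, and let $F$ be the maximum of $f_\alpha$ over virtual actions. Rewards are nonnegative, and each type has a real action whose sum includes the maximizer. Hence $\Phi(u_\alpha)\ge F$. Since $\pi$ does not depend on $t$, we also have $f'_\alpha\le F$.

For a type $\theta$, group the internal nodes by depth and hash value. In one group, order the masses $\alpha(B_a)$ as $m_1\ge m_2\ge\cdots$, and let $e=\sum_{k\ge2}m_k$. A real action associated with this group has $\hat u_\alpha(\theta,b)\le F+e$. Also,
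$$e^2\le\sum_km_k\,e\le\sum_km_k\sum_{k'\ne k}m_{k'}.$$
Let $e_\theta$ be the largest value of $e$ over all groups. Then
$$e_\theta^2\le\sum_{\substack{a\ne a',\ |a|=|a'|<L\\ h_\theta(a)=h_\theta(a')}}\alpha(B_a)\,\alpha(B_{a'}).$$
There are $L$ depths, the masses at each depth sum to at most one, and each pair collides for at most an $L/p$ fraction of types. So the average of $e_\theta^2$ is at most $L^2/p$, and the average of $e_\theta$ is at most $L/\sqrt p\le1/(144L)$.

Together with $f_\alpha([\varnothing^*])\le F$, this gives $\Phi(u'_\alpha)\le F+1/(144L)$. $\square$

**Lemma 4.6.** In every active round, every type $\theta$ and action $b$ satisfy
$$\mathbb E[u'_t(\theta,b)-u_t(\theta,b)\mid\mathcal G_t]\ge\frac1{32L}.$$

*Proof.* All expectations are conditional on $\mathcal G_t$. We first show that every virtual action satisfies
$$\mathbb E[f'_t-f_t]\ge\frac\Delta2\Bigl(\mathbb Ef_t-\frac1q\Bigr). \tag{4}$$
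There are four cases, and $\mathcal G_t$ determines which one applies to $(c,s)$.

1. *The node $c$ is internal and on the path, and $s=\sigma_c$.* By (3), $f'_t-f_t=\Delta\mathbf 1[t\in B_{c^*}]$. The indicator equals one if the path turns right at $c$. If the path turns left, it equals one with probability $1/2$ by Lemma 4.4. So the expected gain is at least $\Delta/2$.
2. *We have $c=a1$ and $t\in B_{a0}$.* With probability $1/(2q)$, the node $c$ is retained and $s=\sigma_c$, and then the gain is at least $-1$. Otherwise $\pi(c,s)=[a0]$ and the gain is $\Delta$. The expected gain is at least $\Delta-1/q\ge\Delta/2$.
3. *We have $c=\lambda_t$.* If $s=\sigma_c$, then $\pi$ fixes the action. If not, then $f_t=0$. So the gain is nonnegative, and $\mathbb Ef_t\le1/q$.
4. *None of the above holds.* Then $f_t=0\le f'_t$.

As $f_t\le1$, each case gives (4).

For a real action, the pair $(u_t,\hat u_t)$ is either $(0,0)$ or the pair $(f_t,f'_t)$ of a virtual action determined by $\mathcal G_t$. So (4) also holds for $(u_t,\hat u_t)$. By (3), $f_t([\varnothing^*])\ge1/2$. Using $(1-\beta)\Delta/2\ge\beta$ and $u_t\ge0$, we obtain
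$$\mathbb E[u'_t-u_t]\ge(1-\beta)\frac\Delta2\Bigl(\mathbb Eu_t-\frac1q\Bigr)+\beta\Bigl(\frac12-\mathbb Eu_t\Bigr)\ge\frac\Delta8-\frac\Delta{2q}\ge\frac\Delta{16}.\qquad\square$$

Combining the two lemmas gives the main lower bound.

**Theorem 4.7.** There is an absolute constant $A$ with the following property. If $C\ge A\log^4T$ and $N\ge A\log^6T$, then there is a distribution over reward sequences on which every learner has
$$\mathbb E\,\mathrm{PolySwap}\ge\frac{T}{288L}=\Omega\Bigl(\frac T{\log T}\Bigr).$$

*Proof.* Since $x_t$ is $\mathcal G_t$-measurable, Lemmas 4.3 and 4.6 give
$$\mathbb E\sum_t\langle u'_t-u_t,x_t\rangle\ge\frac{T}{72L}. \tag{5}$$
By Lemmas 4.2 and 4.5, the expected regret in the constructed instance is at least $T/(144L)$.

To reach exactly $N$ actions, duplicate an existing action in both $u$ and $u'$. To reach exactly $C$ types, make as many full copies of the type set as fit, and give the remaining types zero in both sequences. This multiplies the bound (5) and the shadow error by the same factor, which is at least $1/2$. $\square$

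### 4.4 Static Play Is Far from Optimal

The same certificate gives an explicit manipulation, even against a better informed learner.

**Theorem 4.8.** There is a learner payoff table with $C,N=O(L^6)$ and $M=1+(16L)^L$ for which the following holds. For every game-aware learner, there are optimizer payoffs such that:

1. a non-responsive strategy earns at least $T\cdot\mathrm{Stack}+T/(144L)$ in expectation;
2. no static strategy forms an $\varepsilon$-Nash equilibrium with the learner for any $\varepsilon<T/(288L)$.

*Proof.* Give the optimizer one action for each leaf and each labeling of its path, with the rewards of Section 4.3. Add one idle action with zero rewards. Observing past actions reveals nothing beyond $\mathcal G_t$, so (5) still holds. Fix coins and labels for which (5) holds in expectation over the learner's randomness alone.

Active rounds use distinct actions. Give those actions their shadows $u'_t$, and give all other actions $u'=0$. Set $w=u'-u$, whose entries lie in $[-1,1]$. Rewards are nonnegative, so weight on the other actions cannot decrease $\Phi(u_\alpha)$. Hence Lemma 4.5 and inequality (1) extend to all $\alpha\in\Delta_M$, with $\eta=1/(144L)$.

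It follows that $\mathrm{Stack}\le\eta$, while the fixed schedule earns at least $2\eta T$. This proves the first claim.

Now suppose a static $\alpha$ forms an $\varepsilon$-Nash equilibrium with the learner. The learner then earns at least $T\Phi(u_\alpha)-\varepsilon$. By (1), the optimizer earns at most $\eta T+\varepsilon$. Switching to the schedule earns at least $2\eta T$, so $2\varepsilon\ge\eta T$. $\square$

## 5 Results for Two Actions

With two actions, a type can no longer choose a depth. Instead, we make the types collectively forecast the labels on the current path, and we perturb the forecast target in a direction that the learner cannot predict.

Use the schedule of Section 4.2 with labels uniform on $\{-1,1\}^J$. Let $\chi$ be the largest value of $|\sigma_c\cdot\sigma_{c'}|/J$ over distinct non-root nodes. The standard maximal inequality for sub-Gaussian variables gives $\mathbb E\chi\le\sqrt{2\ln(4^{L+1})/J}$. Choose $J=O(L^3)$ so that $\mathbb E\chi\le1/(36L)$.

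Put $K=36L$ and $\delta=1/(72L)$. Let $\tau_1,\dots,\tau_K$ be the midpoints of $K$ equal cells of $[-2,2]$.

For a retained internal node $a$, let $\omega_a=2$ if it has one retained child and $\omega_a=1$ if it has two. In an active round with path $a_0,\dots,a_L$, define
$$g_t^l=\omega_{a_l}\mathbf 1[a_{l+1}=a_l^*]\quad(0\le l<L),\qquad g^L_t=0,$$
$$y_t^l=\sigma_{a_l},\qquad W_t^l=g_t^l\,\sigma_{a_l}-\omega_{a_{l-1}}\sigma_{a_{l-1}^*}\quad(1\le l\le L).$$
The entries of $W_t$ have absolute value at most $4$.

The types are the triples $(l,j,k)\in[L]\times[J]\times[K]$, so there are $O(L^5)$ of them. For an action $b\in\{-1,1\}$, set
$$u_t((l,j,k),b)=\frac b4\bigl(y_t^{l,j}-\tau_k\bigr),\qquad u'_t((l,j,k),b)=\frac b4\bigl(y_t^{l,j}+\delta W_t^{l,j}-\tau_k\bigr)+\frac{\delta g_t^0}{8L}.$$

**Lemma 5.1.** The sequence $u'$ is an $\eta$-shadow of $u$, with $\eta=\delta\chi/2+2\delta^2$.

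*Proof.* By homogeneity of $\Phi$, we may assume that $\alpha$ is supported on active rounds. For $|y|\le2$,
$$\frac{y^2+4}4-\frac1{K^2}\le\frac1K\sum_k|y-\tau_k|\le\frac{y^2+4}4 .$$
Indeed, $(y^2+4)/4$ is the mean of $|y-\tau|$ over $\tau\in[-2,2]$. The midpoint rule is exact on every cell except the one containing $y$, where it underestimates the cell's mean by at most $1/K$.

Write $(\cdot,\cdot)$ for the inner product averaged over $(l,j)$. The entries of $y_\alpha+\delta W_\alpha$ lie in $[-2,2]$, so
$$\Phi(u'_\alpha)-\Phi(u_\alpha)\le\frac{2\delta\,(W_\alpha,y_\alpha)+16\delta^2}{16}+\frac1{4K^2}+\frac{\delta g^0_\alpha}{8L}. \tag{6}$$

With sums taken over retained nodes,
$$y_\alpha^l=\sum_{|a|=l}\alpha(B_a)\sigma_a,\qquad W_\alpha^l=\sum_{|a|=l}\omega_a\alpha(B_{a^*})\sigma_a-\sum_{|a|=l-1}\omega_a\alpha(B_a)\sigma_{a^*},$$
where the first sum in $W^l_\alpha$ is absent when $l=L$. Define $S_l=\sum_{|a|=l}\omega_a\alpha(B_a)\alpha(B_{a^*})$ for $l<L$, and $S_L=0$.

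In $W^l_\alpha\cdot y^l_\alpha/J$, the terms that pair a node with itself sum to $S_l-S_{l-1}$. The remaining terms sum to at most $4\chi$. Since $S_0=g^0_\alpha$, averaging over $l$ telescopes to
$$(W_\alpha,y_\alpha)\le-\frac{g^0_\alpha}L+4\chi .$$
Substitute this into (6) and use $1/(4K^2)=\delta^2$. $\square$

**Lemma 5.2.** In every active round, each entry of $\mathbb E[u'_t-u_t\mid\mathcal G_t]$ equals $\delta/(8L)$.

*Proof.* Condition on $\mathcal G_t$ and let $l<L$. If the path turns right at $a_l$, then $g_t^l=1$. If it turns left, then $g^l_t$ is $2$ or $0$ with equal probability, by Lemma 4.4. In both cases $\mathbb Eg_t^l=1$.

Next consider $\omega_{a_{l-1}}\sigma_{a^*_{l-1}}$ for $1\le l\le L$. After a right turn at $a_{l-1}$, it equals $\sigma_{a_l}$. After a left turn, it is either $2\sigma_{a_l}$ or an unseen label of mean zero, with equal probability. Its mean is therefore $\sigma_{a_l}$ when $l<L$. When $l=L$, its mean is zero, because the leaf's label is also unseen.

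Thus $\mathbb EW_t=0$ and $\mathbb Eg_t^0=1$, which proves the claim. $\square$

**Theorem 5.3.** There is an absolute constant $A$ such that the following holds whenever $N\ge2$ and $C\ge A\log^5T$.

1. There is a distribution over reward sequences on which every learner has $\mathbb E\,\mathrm{PolySwap}=\Omega(T/\log^2T)$.
2. For every learner, there is a game with $T$ optimizer actions in which a non-responsive strategy earns $T\cdot\mathrm{Stack}+\Omega(T/\log T)$ in expectation.

*Proof.* Lemmas 4.3 and 5.2 give
$$\mathbb E\sum_t\langle u'_t-u_t,x_t\rangle\ge\frac{\delta T}{18L}=4\delta^2T.$$
Lemma 5.1 and the choice of $J$ give $\mathbb E\eta\le3\delta^2$. Therefore
$$\mathbb E\Bigl[\sum_t\langle u'_t-u_t,x_t\rangle-\eta T\Bigr]\ge\delta^2T. \tag{7}$$
The first claim follows from (2).

For the second, fix coins and labels for which (7) holds over the learner's randomness alone. Give optimizer action $t$ the payoff $(u'_t-u_t)/(2\delta)$, whose entries lie in $[-1,1]$. By (1), $\mathrm{Stack}\le\eta/(2\delta)$. Playing action $t$ in round $t$ exceeds $T\cdot\mathrm{Stack}$ by at least $\delta T/2=T/(144L)$.

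Larger values of $C$ and $N$ are handled as in Theorem 4.7. $\square$

**Corollary 5.4.** To guarantee expected polytope swap regret at most $\varepsilon T$, a learner needs
$$T\ge\exp\bigl(\Omega(\min\{\varepsilon^{-1},C^{1/4},N^{1/6}\})\bigr).$$
For every $N\ge2$, it also needs
$$T\ge\exp\bigl(\Omega(\min\{\varepsilon^{-1/2},C^{1/5}\})\bigr).$$
In particular, fix $\gamma>0$. Any guarantee $R(C)\,T^{1-\gamma}$ that holds for two actions and all $T$ must have $R(C)=\exp(\Omega(C^{1/5}))$.

*Proof.* If $T$ is below either threshold, with a small enough constant, then the corresponding theorem applies and gives regret above $\varepsilon T$. For the last claim, apply Theorem 5.3 with $\log T=\Theta(C^{1/5})$. $\square$

## 6 Discussion and Conclusion

Without private types, swap regret vanishes after polynomially many rounds, and static play then becomes nearly optimal against the learner. With private types, this can take exponentially long. The opponent who profits in the meantime makes no threats and never observes the learner's play. It relies only on the learner not knowing when the current phase will end.

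Two quantitative gaps remain. With polylogarithmically many types and actions, the minimax regret lies between $T/\log T$ and $T\log\log T/\log T$, up to constants. With two actions, our lower bound is weaker by a factor $\log T$. Our instances are also purpose-built, so particular auctions or pricing games may allow much faster rates.

## Appendix A: Proof of Lemma 3.2

This is the algorithm and argument of [7, 15], with Hedge run separately for each type.

Let $\Lambda=\ln^2T\cdot\ln2N$ and $D=\lfloor\ln T/\ln\Lambda\rfloor$. If $D=0$, the trivial bound $2T$ suffices. Otherwise put $H=\lceil T^{1/D}\rceil$. Then $H\ge\Lambda\ge D^2\ln2N$ and $T\le H^D\le eT$. Pad the horizon to $H^D$ rounds with zero rewards.

For $d=0,\dots,D$, divide time into *level-$d$ blocks* of length $H^{D-d}$. Let $u_B$ be the sum of the rewards in block $B$. Within each block of level $d-1$, run a fresh copy of Hedge for each type over the $H$ sub-blocks, using their average rewards. This produces one strategy $x_B$ for each block of level $d\ge1$. In each round, play the average of the $D$ strategies whose blocks contain that round.

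Put $V_d=\sum_{B\text{ at level }d}\Phi(u_B)$. The regret bound for Hedge gives
$$\sum_{B\text{ at level }d}\langle u_B,x_B\rangle\ge V_{d-1}-O\Bigl(T\sqrt{\ln(2N)/H}\Bigr)=V_{d-1}-O(T/D).$$

Decompose each $x_B$ into vertices in one fixed way throughout $B$. After any swap, this component earns at most $\Phi(u_B)$ on $B$. Hence
$$\mathrm{PolySwap}\le\frac1D\sum_{d=1}^D\bigl(V_d-V_{d-1}+O(T/D)\bigr)=\frac{V_D-V_0}D+O(T/D)=O(T/D).\qquad\square$$
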